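\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks,bookmarksnumbered]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dimr}{\dim_{\mathrm{rect}}}
\newcommand{\dimt}{\dim_{\mathrm{top}}}

\title[Intermediate curvature and topological dimension]
{Positive intermediate curvature and\\
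the topological dimension of Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C21, 53C23; Secondary 53C42, 54F45}
\keywords{Intermediate curvature, Ricci limit space, asymptotic cone,
topological dimension, rectifiable dimension, Bakry--\'Emery curvature}

\begin{document}

\begin{abstract}
We show that the topological dimension of a Ricci limit space can exceed
its rectifiable dimension by any prescribed amount. For every $d\geq1$
we construct an integer $m$ and a complete manifold of positive Ricci
curvature such that each of its asymptotic cones $X$ satisfies
$$
 \dimr X=m\,\,\text{and}\,\,\dimt X=m+d.
$$
The same dimensions occur for a limit of closed manifolds with
$\Ric\geq-1$ whose $(m+1)$-intermediate curvature tends to $+\infty$.
Thus positive intermediate curvature, which forces $m$-dimensional
volume growth, does not force the large-scale limits to be topologically
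$m$-dimensional. The examples are built from almost minimal zero sets
of approximate solutions of the heat equation in high dimensions.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A guiding idea of Gromov \cite[Section~2.A]{Gromov} is that uniformly
positive curvature removes a definite number of dimensions from a
manifold at large scales. The number should depend on which curvature
is positive. Following Brendle, Hirsch, and Johne \cite{BHJ}, the
$(m+1)$-intermediate curvature of $(M^n,g)$ is
$$
 \mathcal C_{m+1}(e_1,\ldots,e_{m+1})
 =\sum_{a=1}^{m+1}\sum_{b=a+1}^{n}\Rm(e_a,e_b,e_b,e_a),
$$
where $e_1,\ldots,e_n$ is an orthonormal basis. It depends only on the
span of $e_1,\ldots,e_{m+1}$. For $m=1$ it is the bi-Ricci curvature,
and for $m=n-2$ it is half the scalar curvature.

At the level of volume, this idea has been confirmed. For complete
noncompact manifolds with $\Ric\geq0$ and uniformly positive bi-Ricci
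curvature, the work of Antonelli and Xu \cite{AntonelliXu}, Zhou and
Zhu \cite{ZhouZhu}, and Zhu \cite{Zhu} gives linear volume growth with
the sharp constant in every dimension. For scalar curvature, the bound
$\Vol B_R\leq C(n)R^{n-2}$ appears in recent preprints of Ge \cite{Ge},
Kong and Zhu \cite{KongZhu}, and Antonelli \cite{Antonelli}. More
generally, Antonelli \cite{Antonelli} and Koirala \cite{Koirala} showed
that
\begin{equation}\label{eq:volume}
 \Ric\geq-\epsilon^2\,\,\text{and}\,\,\mathcal C_{m+1}\geq1
 \quad\Longrightarrow\quad
 \Vol B_R\leq C(n)R^m\,\,\text{whenever }\epsilon R\leq c(n).
\end{equation}

It is natural to ask whether the spaces seen at large scales really are
$m$-dimensional. These are Ricci limit spaces, that is, pointed
Gromov--Hausdorff limits of complete $n$-manifolds with a common lower
Ricci bound. By Colding and Naber \cite{ColdingNaber}, such a space $X$
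has a \emph{rectifiable dimension} $\dimr X$. It is the unique integer
$l$ such that the tangent cone is $\R^l$ at almost every point for the
limit measure. The splitting obstruction in
\cite[Section~3]{Antonelli} gives $\dimr X\leq m$ when
$\mathcal C_{m+1}\to+\infty$ along the sequence. Writing $\dimt$ for
the covering dimension, one is led to the following basic question.

\begin{question}\label{ques:dimension}
Does every Ricci limit space satisfy $\dimt X\leq\dimr X$?
Is it at least true that $\dimt X\leq m$ when $X$ is a limit of manifolds
with $\Ric\geq-1$ and $\mathcal C_{m+1}\to+\infty$?
\end{question}

The two dimensions agree for noncollapsed limits by Cheeger and Colding
\cite{CheegerColding}. They also agree in rectifiable dimension one
\cite{Chen,KitabeppuLakzian}, which settles the bi-Ricci case; for
rectifiable dimension two, see the recent work of Bru\`e and Deng
\cite{BrueDeng}. The closest results in the negative direction concern
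other invariants. Pan and Wei \cite{PanWei} found limits whose
\emph{Hausdorff} dimension exceeds the rectifiable dimension. Their
spaces are homeomorphic to half-planes, and the excess comes from a
snowflaked boundary line. Hupp, Naber, and Wang \cite{HNW} and Zhou
\cite{Zhou} found limits in which no open set is a manifold. We know of
no earlier example with $\dimt X>\dimr X$.

Our main result provides such examples.

\begin{theorem}\label{thm:main}
For every integer $d\geq1$ there are an integer $m$, a number
$\alpha>0$, and a connected complete noncompact Riemannian manifold
$(M,g)$ with a point $o$ such that
$$
 \Ric_M>0\,\,\text{and}\,\,
 \mathcal C_{m+1}\geq\bigl(1+d_g(o,\cdot)\bigr)^{\alpha-2},
$$
and every asymptotic cone $X$ of $M$ satisfies
\begin{equation}\label{eq:dimensions}
 \dimr X=m\,\,\text{and}\,\,\dimt X=m+d.
\end{equation}
More precisely, $X$ contains a closed set $\mathcal S$ which is
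bi-Lipschitz to $(\R^{m+d},|\cdot|^{1/2})$, and $X\setminus\mathcal S$
is an $m$-dimensional manifold with boundary.
\end{theorem}

The construction has a compact version with uniform curvature bounds.

\begin{corollary}\label{cor:closed}
For every $d\geq1$ there are integers $m,n$ and connected closed
Riemannian $n$-manifolds $M_i$ with
$$
 \Ric_{M_i}\geq-1,\quad \sup_i\diam M_i<\infty,
 \,\,\text{and}\,\,\min_{M_i}\mathcal C_{m+1}\to+\infty,
$$
which converge to a compact space $X$ satisfying \eqref{eq:dimensions}.
\end{corollary}

Both parts of Question~\ref{ques:dimension} therefore have a negative
answer. After rescaling, the manifolds $M_i$ satisfy the hypotheses of
\eqref{eq:volume} with $\epsilon\to0$. Since the cones in
Theorem~\ref{thm:main} are $\mathrm{RCD}(0,\dim M)$ spaces, we also see
that the essential dimension of Bru\`e and Semola \cite{BrueSemola} does
not bound the topological dimension.

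We note two limitations. The integer $m$ is large, and we do not
determine its least possible value. Also, each $M_i$ maps to an
$m$-dimensional space with small fibers, so the examples do not decide
whether noncollapsing can be removed from the Urysohn width estimate in
\cite{Antonelli}.

The proof starts from the periodic hypersurface
$$
 \Sigma=\{y\in\R^k:\cos y_1+\cdots+\cos y_k=0\},
$$
where $k$ is odd and large. It has dimension $k-1$, but from far away it
looks like $\R^k$. We build a weighted manifold $W$ with a height
function $\tau>0$ whose cross-section at height $2^{i}$ is
$(4^{i-1}\Sigma)^J\times\Sph^k$, where $J=d+2$. As $\tau\to0$, the first
factor fills out $\R^{Jk}$, and this produces the set $\mathcal S$. The
whole construction is invariant under the group $O(k)$ fixing the poles
of $\Sph^k$. Once its orbits are collapsed, the remaining dimension is
$$
 m=J(k-1)+2=Jk-d.
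$$

The difficulty is to pass from $\Sigma$ to the finer hypersurface
$\frac14\Sigma$ while keeping the Bakry--\'Emery curvature positive. We
realize $W$ as a submanifold of a weighted space modeled on the Grushin
geometry of the Pan--Wei examples \cite{PanWei,DHPW}. The volume
estimates in \cite{Zhu} use the Gauss equation to transfer curvature to
almost minimal hypersurfaces, and we use it in the same way. The weight
has a strong drift in the direction of $\tau$, so the weighted Laplacian
is close to a heat operator, with time running toward $\tau=0$. We take
$W$ to be the common zero set of $J$ approximate solutions of this heat
equation. Trading time for a spatial direction follows Ilmanen
\cite{Ilmanen} and Perelman \cite[Section~6]{PerelmanEntropy}, and
the use of the heat equation to move level sets by mean curvature goes
back to Merriman, Bence, and Osher \cite{MBO}.

Heat flow favors low frequencies, so it cannot refine $\Sigma$ directly.
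The main observation is that a sphere can serve as a relay, because
positive curvature allows its radius to decrease as well as increase.
When the sphere is large, its first eigenfunction overtakes the function
defining $\Sigma$. We then shrink the sphere until its frequency is so
high that the function defining $\frac14\Sigma$ overtakes it in turn.
One sphere serves all $J$ factors, one after another.

The zero sets are strongly curved where their topology changes. We pay
for this with a conformal factor on the cross-sections, a device related
to the time change in \cite{CMT}. Here the high dimension is essential.
The gain is a Laplacian, which sums over $k$ directions, whereas the
loss in the Gauss equation involves only operator norms.

\subsection*{Arrangement of the paper}

Section~\ref{sec:ambient} introduces the weighted ambient space and
estimates its curvature. Section~\ref{sec:submanifold} constructs the
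submanifold $W$. In Section~\ref{sec:proof}, we turn $W$ into a complete
manifold of positive Ricci curvature and prove Theorem~\ref{thm:main}
and Corollary~\ref{cor:closed}. Appendix~\ref{sec:warped} contains the
warped product computation used to collapse the orbits.

\section{A self-similar weighted ambient space}
\label{sec:ambient}

In this section, we construct the space that will contain $W$. For a
function $f$ on a Riemannian manifold, we write
$$
 \Ric_f=\Ric+\nabla^2f\,\,\text{and}\,\,
 \Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle.
$$

Fix an integer $J\geq3$. For $1\leq j\leq J$, choose disjoint
nondegenerate closed intervals $I_j^-,I_j^+\subset(1,2)$, with $I_j^-$ to
the left of $I_j^+$, such that the convex hulls $K_j$ of
$I_j^-\cup I_j^+$ are pairwise disjoint. Choose smooth functions
$\xi_j:[1,2]\to[0,1]$ with
$$
 \xi_j=0\,\,\text{on }[1,\max I_j^-]
 \,\,\text{and}\,\,\xi_j=1\,\,\text{on }[\min I_j^+,2].
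$$
Choose also a smooth function $R:(0,\infty)\to(0,\infty)$ with
$R(2\tau)=2R(\tau)$ such that, for every $j$,
$$
 R(\tau)=\tau^{-1}\,\,\text{near }\tau=1,\quad
 R=2\,\,\text{on }I_j^+,\,\,\text{and}\,\,
 R=\tfrac1{10}\,\,\text{on }I_j^-.
$$

Let $k$ be a large odd integer. \emph{In Sections~\ref{sec:ambient}
and~\ref{sec:submanifold}, the positive constants $c,C$, and those
implicit in $O(\cdot)$, are independent of $k$. The norm of a tensor is
the supremum of its absolute values on unit vectors.}

For $y\in\R^k$, set
$$
 U(y)=\sum_{i=1}^k\cos y_i\,\,\text{and}\,\,
 Q(y)=|\nabla U|^2=\sum_{i=1}^k\sin^2y_i.
$$
Consider the manifold
$$
 Z=(0,\infty)\times(\R^k)^J\times\Sph^k
$$
with points $(\tau,x,\theta)$, where $x=(x_1,\ldots,x_J)$, and the
dilation
$$
 \Phi(\tau,x,\theta)=(2\tau,4x,\theta).
$$
On the shell $\{1\leq\tau\leq2\}$, define
\begin{align*}
 h&=-\frac{\log k}{k}\sum_{j=1}^J
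 \Bigl(\xi_j\log\bigl(Q(x_j)+\tfrac1k\bigr)
 +(1-\xi_j)\log\bigl(Q(4x_j)+\tfrac1k\bigr)\Bigr),\\
 P&=\sum_{j=1}^J\left(\frac{\xi_j}{Q(x_j)+1/k}
 +\frac{1-\xi_j}{Q(4x_j)+1/k}\right).
\end{align*}
Note that $0<P\leq Jk$. The function $h$ is independent of $\tau$ near
both ends of $[1,2]$, and $h(2,4x)=h(1,x)$. It therefore extends
smoothly to $Z$ with $h\circ\Phi=h$.

Put $r=k\tau$ and $\beta=k^{3/2}$, and let $n_0=(J+1)k$ be the dimension
of the slices $\{\tau=\text{const}\}$. We equip $Z$ with the metric
\begin{equation}\label{eq:ambient-metric}
 G=dr^2+e^{2h}g_\tau,\,\,\text{where}\,\,
 g_\tau=\tau^{-2}|dx|^2+kR(\tau)^2g_{\Sph^k},
\end{equation}
and with the weight function
$$
 f=n_0h+k\log R-(\beta+Jk)\log\tau.
$$
The measure $e^{-f}\,dV_G$ is a constant multiple of
$r^\beta\,dr\,dx\,d\theta$. Moreover,
\begin{equation}\label{eq:self-similar}
 \Phi^*G=4G\,\,\text{and}\,\,f\circ\Phi=f-(\beta+Jk-k)\log2.
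\end{equation}

We denote by $D$ and $\Delta_\tau$ the connection and the Laplacian of
the product metric $g_\tau$ on a slice. A tangent vector of $Z$ is
written as $v=v^r\partial_r+\bar v$, with $\bar v$ tangent to the slice.
The goal of this section is the following estimate.

\begin{proposition}\label{prop:ambient}
If $k$ is sufficiently large, then on $\{1\leq\tau\leq2\}$ we have
\begin{align}
 \Ric_f(v,v)&\geq ck^{-1/2}|v|^2+(\log k)P|\bar v|^2,
 \label{eq:ambient-ricci}\\
 |\Rm(v,e,e,v)|&\leq C\bigl(P|\bar v|^2+k^{-1}|v|^2\bigr)
 \label{eq:ambient-sectional}
\end{align}
for every vector $v$ and every unit vector $e$.
\end{proposition}

We first record the estimates for the conformal factor.

\begin{lemma}\label{lem:conformal}
For large $k$, on $\{1\leq\tau\leq2\}$ we have
\begin{gather*}
 |h|+|\partial_\tau h|+|\partial_\tau^2h|\leq\frac{C(\log k)^2}{k},
 \qquad |Dh|+|D\partial_\tau h|\leq\frac{C\log k}{\sqrt k},\\
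 |Dh|\leq\frac{C\log k}{k}\sqrt P,\qquad
 |D^2h|\leq\frac{C\log k}{k}P,
\end{gather*}
and
\begin{equation}\label{eq:conformal-gain}
 -\Delta_\tau h\geq\frac32(\log k)P-\frac{C\log k}{k}.
\end{equation}
\end{lemma}

\begin{proof}
On Euclidean $\R^k$, we have
$$
 0\leq Q\leq k,\quad|\nabla Q|^2\leq4Q,\quad|\nabla^2Q|\leq2,
 \,\,\text{and}\,\,\Delta Q=2k-4Q.
$$
Hence $L=\log(Q+1/k)$ satisfies $|L|\leq2\log k$ and
$$
 |\nabla L|^2\leq\frac4{Q+1/k}\leq4k,\quad
 |\nabla^2L|\leq\frac6{Q+1/k},\quad
 \Delta L\geq\frac{2k-4}{Q+1/k}-4.
$$
Apply these bounds to the $2J$ summands of $h$. The changes of scale
involve only the factors $\tau$ and $4\tau$, which lie in $[1,8]$.
\end{proof}

In particular, $e^{2h}\to1$ uniformly as $k\to\infty$. Thus $g_\tau$ and
$\hat g=e^{2h}g_\tau$ define the same norms up to a factor $1+o(1)$.

\begin{proof}[Proof of Proposition~\ref{prop:ambient}]
Let $S=\frac12\hat g^{-1}\partial_r\hat g$ be the shape operator of the
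slices. Then $S=(\partial_rh)\operatorname{Id}+S_0$, where $S_0$ equals
$-1/r$ on the Euclidean factor and $\partial_r\log R$ on the sphere.
The tensor $S_0$ is $D$-parallel, and the connection $\hat\nabla$ of
$\hat g$ differs from $D$ by a tensor of norm at most $3|Dh|$. Since
$\partial_r=k^{-1}\partial_\tau$, Lemma~\ref{lem:conformal} gives
\begin{equation}\label{eq:shape}
 |S|+|\hat\nabla S|\leq Ck^{-1},\quad|\partial_rS|\leq Ck^{-2},
 \,\,\text{and}\,\,|\hat\nabla S_0|\leq Ck^{-1}|Dh|.
\end{equation}

The curvature tensor of $g_\tau$ is $O(k^{-1})$. Hence that of $\hat g$
has norm at most
$$
 C\bigl(k^{-1}+|D^2h|+|Dh|^2\bigr)\leq C(k^{-1}+P).
$$
By \eqref{eq:shape} and the Gauss, Codazzi, and Riccati equations,
$\Rm(v,e,e,v)$ differs from
$\Rm_{\hat g}(\bar v,\bar e,\bar e,\bar v)$ by $O(k^{-1}|v|^2)$.
This proves \eqref{eq:ambient-sectional}.

We have $\partial_rf=\tr S-\beta/r$, and $f-n_0h$ is constant on each
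slice. Tracing the same three equations and adding $\nabla^2f$, we obtain
\begin{align*}
 \Ric_f(\partial_r,\partial_r)&=\beta r^{-2}-\tr(S^2),\\
 \Ric_f(\partial_r,\bar v)
 &=(\operatorname{div}_{\hat g}S)(\bar v)-n_0\,dh(S\bar v),\\
 \Ric_f(\bar v,\bar v)
 &=(\Ric_{\hat g}+n_0\hat\nabla^2h)(\bar v,\bar v)
 -\frac\beta r\langle S\bar v,\bar v\rangle
 -\langle(\partial_rS)\bar v,\bar v\rangle.
\end{align*}
We estimate these in order. Since $\beta r^{-2}=k^{-1/2}\tau^{-2}$ and
$\tr(S^2)\leq Cn_0k^{-2}$, the first expression is at least $ck^{-1/2}$.

The second expression has absolute value at most
$$
 C\bigl(|D\partial_rh|+n_0k^{-1}|Dh|\bigr)|\bar v|
 \leq Ck^{-1}\bigl(1+(\log k)\sqrt P\bigr)|\bar v|.
$$
Its contribution to $\Ric_f(v,v)$ is therefore at least
$-P|\bar v|^2-Ck^{-1}|v|^2$.

For the third expression, the conformal change formulas give
$$
 \Ric_{\hat g}+n_0\hat\nabla^2h
 =\Ric_{g_\tau}-(\Delta_\tau h)g_\tau
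 +2D^2h-(n_0+2)\,dh\otimes dh+2|Dh|^2g_\tau
$$
on each slice. The last three terms are $O(k^{-1}(\log k)^2P)$. On the
Euclidean factor, we have $\Ric_{g_\tau}=0$ and
$$
 -\frac\beta rS=\frac1{\sqrt k\,\tau^2}+O\bigl(k^{-3/2}(\log k)^2\bigr).
$$
On the sphere, we have $\Ric_{g_\tau}=\frac{k-1}{kR^2}g_\tau\geq cg_\tau$,
while $\frac\beta rS=O(k^{-1/2})$. With \eqref{eq:conformal-gain}, this
shows that
$$
 \Ric_f(\bar v,\bar v)\geq
 \Bigl(ck^{-1/2}+\frac54(\log k)P\Bigr)|\bar v|^2
$$
for large $k$. Adding the three contributions proves
\eqref{eq:ambient-ricci}.
\end{proof}

\section{An almost minimal submanifold with positive weighted curvature}
\label{sec:submanifold}

In this section, we construct the submanifold $W$. Let
$z:\Sph^k\to[-1,1]$ be the last coordinate function, and let $O(k)$ act
on $Z$ by the orthogonal transformations of $\Sph^k$ preserving $z$.
The lattice $\Gamma=(2\pi\mathbb Z)^{Jk}$ acts on the shell
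$\{1\leq\tau\leq2\}$ by translation in $x$. Both actions preserve $G$
and $f$.

\begin{proposition}\label{prop:submanifold}
If the odd integer $k$ is sufficiently large, there is a properly
embedded smooth submanifold $W\subset Z$ of codimension $J$, invariant
under $\Phi$ and $O(k)$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $W\cap\{1\leq\tau\leq2\}$ is connected and
$\Gamma$-invariant, with compact quotient.
\item Near $\tau=1$, the manifold $W$ is the product of an interval with
$Y=W\cap\{\tau=1\}$. There its metric is $k^2d\tau^2+\tau^{-2}g_Y$, and
$f=f|_Y-(\beta+n_0)\log\tau$.
\item The induced metric and the restriction of $f$ satisfy
$$
 \Ric_f^W\geq ck^{-1/2}\tau^{-2}.
$$
\end{enumerate}
\end{proposition}

On the shell, $W$ will be given by equations $u_1=\cdots=u_J=0$ of the
form
\begin{equation}\label{eq:defining}
 u_j=p(\tau)\,U(\nu x_j)-q(\tau)\,z(\theta),
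\end{equation}
where $\nu\in\{1,4\}$ and $p,q\geq0$ depend on $j$ and on the range of
$\tau$. Outside $I_j^-\cup I_j^+$, we take
$$
 u_j=\begin{cases}
 U(x_j)&\text{to the right of }I_j^+,\\
 -z&\text{between }I_j^-\text{ and }I_j^+,\\
 U(4x_j)&\text{to the left of }I_j^-.
 \end{cases}
$$
Now let $I=I_j^+$ and $\nu=1$, or $I=I_j^-$ and $\nu=4$. With $\tau_I$
the midpoint of $I$, set
$$
 E(\tau)=\int_{\tau_I}^\tau s\bigl(R(s)^{-2}-\nu^2s^2\bigr)\,ds
 \,\,\text{for }\tau\in I.
$$
This function is independent of $k$. By the choice of $R$,
\begin{equation}\label{eq:relay}
 E'\leq-\tfrac34\,\,\text{on }I_j^+\,\,\text{and}\,\,
 E'\geq36\,\,\text{on }I_j^-.
\end{equation}
Fix $c_0>0$ such that $|E|>2c_0$ at the endpoints of all these intervals.
Fix a smooth function $\zeta:\R\to[0,1]$ equal to one on
$(-\infty,c_0]$ and to zero on $[2c_0,\infty)$. On $I$, we use
\eqref{eq:defining} with
$$
 p=\zeta(E)\,\,\text{and}\,\,q=\zeta(-E)\,e^{\sqrt kE}.
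$$
By \eqref{eq:relay}, near each endpoint of $I$ this defines a positive
multiple of the function used on the adjacent interval. The zero sets
therefore fit together. The equations are $U(x_j)=0$ near $\tau=2$ and
$U(4x_j)=0$ near $\tau=1$. Hence their common zero set extends to a
$\Phi$-invariant closed set $W\subset Z$.

The next lemma shows that each $u_j$ is a regular defining function and
almost solves a heat equation along $W$.

\begin{lemma}\label{lem:defining}
Let $u=u_j$. For large $k$, at every point of
$W\cap\{1\leq\tau\leq2\}$ we have
\begin{equation}\label{eq:gradient}
 |\nabla u|\geq c\left(\frac p{\sqrt P}+\frac q{\sqrt k}\right)>0
\end{equation}
and
\begin{equation}\label{eq:derivatives}
\begin{gathered}
 |D\partial_ru|\leq Ck^{-1/2}|\nabla u|,\qquad
 |\partial_r^2u|\leq Ck^{-1/2}|\partial_ru|+k^{-5}|\nabla u|,\\
 \Bigl|\frac\beta r\partial_ru+\Delta_\tau u\Bigr|\leq k^{-5}|\nabla u|.
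\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Throughout the proof, $U$ and $Q$ are evaluated at $y=\nu x_j$. Choose
signs $s_i\in\{\pm1\}$ with $s_i\cos y_i\geq0$. Then
$$
 \Bigl|U-\sum_is_i\Bigr|\leq\sum_i(1-|\cos y_i|)\leq Q.
$$
Since $k$ is odd, $\sum_is_i$ is an odd integer. Therefore
\begin{equation}\label{eq:odd}
 Q+|U|\geq1.
\end{equation}
By the choice of $\xi_j$, we have $1/P\leq Q+1/k$ wherever $p\neq0$.
We also have
\begin{equation}\label{eq:slice-derivatives}
\begin{aligned}
 |Du|^2&\geq c\bigl(p^2Q+k^{-1}q^2(1-z^2)\bigr),\\
 \Delta_\tau u&=-\nu^2\tau^2pU+R^{-2}qz,
\end{aligned}
\end{equation}
and $pU=qz$ on $W$. We distinguish three cases.

\medskip
\noindent\textbf{Case 1.} $\tau\in I_j^\pm$ and $|E|\leq c_0$.

Here $p=1$ and $q=e^{\sqrt kE}$. Thus
$\partial_rq=k^{-1/2}E'q$ and $|\partial_r^2q|\leq Ck^{-1}q$. Since
$|E'|\geq3/4$, we have $(\partial_ru)^2\geq ck^{-1}q^2z^2$. Together with
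\eqref{eq:slice-derivatives}, this gives
$$
 |\nabla u|^2\geq c(Q+k^{-1}q^2).
$$
By \eqref{eq:odd}, either $Q\geq1/2$ or $q\geq|U|\geq1/2$. In both cases
$Q+k^{-1}q^2\geq\frac14(Q+1/k)$, and \eqref{eq:gradient} follows.
Moreover,
$$
 |D\partial_ru|\leq Ck^{-1}q\leq Ck^{-1/2}|\nabla u|
 \,\,\text{and}\,\,
 |\partial_r^2u|\leq Ck^{-1}q|z|\leq Ck^{-1/2}|\partial_ru|.
$$
Finally, $\beta/r=\sqrt k/\tau$, so the definition of $E$ gives
$$
 \frac\beta r\partial_ru+\Delta_\tau u
 =-(R^{-2}-\nu^2\tau^2)qz-\nu^2\tau^2U+R^{-2}qz
 =-\nu^2\tau^2u=0.
$$

\medskip
\noindent\textbf{Case 2.} Either $\tau\in I_j^\pm$ and $E<-c_0$, or
$\tau\notin K_j$.

Here $p=1$, while $q$ and its first two $r$-derivatives are
$O(e^{-c_0\sqrt k})$. Since $|U|\leq q$, \eqref{eq:odd} gives $Q\geq1/2$.
Hence $|\nabla u|^2\geq cQ\geq c/2$, which implies \eqref{eq:gradient}.
The left-hand sides in \eqref{eq:derivatives} are all
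$O(\sqrt k\,e^{-c_0\sqrt k})$, so these inequalities hold as well.

\medskip
\noindent\textbf{Case 3.} Either $\tau\in I_j^\pm$ and $E>c_0$, or $\tau$
lies between $I_j^-$ and $I_j^+$.

Between the two intervals we have $u=-z=0$, and all assertions are
immediate. Otherwise $q=e^{\sqrt kE}\geq e^{c_0\sqrt k}$ and
$q|z|=p|U|\leq k$. Thus $|z|\leq1/2$ and $|\nabla u|\geq ck^{-1/2}q$.
This gives \eqref{eq:gradient}, because $p/\sqrt P\leq\sqrt{k+1}$. The
quantities $\partial_ru$, $\partial_r^2u$, and $\Delta_\tau u$ are
$O(k)$, which is exponentially small compared with $|\nabla u|$. Finally,
$$
 |D\partial_ru|\leq C(\sqrt k+k^{-1}q)\leq Ck^{-1/2}|\nabla u|.\qedhere
$$
\end{proof}

Since the intervals $K_j$ are disjoint, near any given value of $\tau$ at
most one of the functions $u_j$ depends on $(\tau,\theta)$. Also, $u_j$
depends on $x$ only through $x_j$. The vectors
$$
 e_j=\frac{\nabla u_j}{|\nabla u_j|},\qquad1\leq j\leq J,
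$$
are therefore orthonormal along $W$. In particular, $W$ is a smooth
submanifold of codimension $J$. Set
$$
 A_j=\frac{\nabla^2u_j}{|\nabla u_j|}\,\,\text{and}\,\,
 \mathbf H_j=\tr_{TW}A_j-\langle\nabla f,e_j\rangle.
$$
The second fundamental form of $W$ is $-\sum_jA_j|_{TW}\,e_j$, and the
functions $\mathbf H_j$ are the components of its weighted mean
curvature. We estimate them in terms of $P$ and
$$
 \delta=k^{-1/2}(\log k)^2.
$$

\begin{lemma}\label{lem:second-form}
For large $k$, on $W\cap\{1\leq\tau\leq2\}$ we have
\begin{align}
 |A_j(v,v')|&\leq C\bigl(\sqrt P\,|\bar v|+\delta|v|\bigr)|v'|
 &&\text{for }v,v'\in TZ,\label{eq:A-general}\\
 |A_j(v,v)|&\leq C\bigl(\sqrt P\,|\bar v|^2+\delta|\bar v||v|
 +k^{-5}|v|^2\bigr)&&\text{for }v\in TW,\label{eq:A-tangent}\\
 |\mathbf H_j|&\leq C\bigl(\sqrt P+\delta\bigr).\label{eq:H}
\end{align}
\end{lemma}

\begin{proof}
Write $u=u_j$. The Hessian of $u$ has components
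\begin{align*}
 \nabla^2u(\partial_r,\partial_r)&=\partial_r^2u,\\
 \nabla^2u(\partial_r,\bar v)&=\bar v(\partial_ru)-du(S\bar v),\\
 \nabla^2u(\bar v,\bar v')&=\hat\nabla^2u(\bar v,\bar v')
 +(\partial_ru)\langle S\bar v,\bar v'\rangle.
\end{align*}
The Euclidean Hessian of $U$ has norm at most one, and
$|D^2z|\leq C/k$. By \eqref{eq:gradient} and Lemma~\ref{lem:conformal},
$$
 |\hat\nabla^2u|\leq C\bigl(p+k^{-1}q+|Dh||Du|\bigr)
 \leq C\bigl(\sqrt P+\delta\bigr)|\nabla u|.
$$
Using \eqref{eq:shape} and \eqref{eq:derivatives}, we obtain
$$
 \Bigl|A_j(v,v')-\frac{\partial_r^2u}{|\nabla u|}v^r(v')^r\Bigr|
 \leq C\bigl(\sqrt P\,|\bar v||\bar v'|
 +\delta|\bar v||v'|+\delta|v||\bar v'|\bigr).
$$
Since $|\partial_r^2u|\leq C\delta|\nabla u|$, this proves
\eqref{eq:A-general}. If $v$ is tangent to $W$, then $du(v)=0$, so
$|\partial_ru||v^r|\leq|\nabla u||\bar v|$. Hence \eqref{eq:derivatives}
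gives
$$
 \frac{|\partial_r^2u|}{|\nabla u|}(v^r)^2
 \leq Ck^{-1/2}|\bar v||v|+k^{-5}|v|^2,
$$
which proves \eqref{eq:A-tangent}.

From the form of the measure $e^{-f}\,dV_G$, we have
$$
 \Delta_fu=\partial_r^2u+\frac\beta r\partial_ru
 +e^{-2h}\bigl(\Delta_\tau u-2g_\tau(Dh,Du)\bigr).
$$
On $W$, the identity $pU=qz$ together with \eqref{eq:slice-derivatives}
and \eqref{eq:gradient} gives
$|\Delta_\tau u|\leq Cq\leq C\sqrt k|\nabla u|$. Thus
$|(e^{-2h}-1)\Delta_\tau u|\leq C\delta|\nabla u|$ by
Lemma~\ref{lem:conformal}. With \eqref{eq:derivatives}, we conclude that
$|\Delta_fu|\leq C\delta|\nabla u|$. Now \eqref{eq:H} follows from
\eqref{eq:A-general} and
$$
 \mathbf H_j=\frac{\Delta_fu_j}{|\nabla u_j|}
 -\sum_{i=1}^JA_j(e_i,e_i).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:submanifold}]
The invariance properties and the compactness of the quotient are clear
from the equations. Near $\tau=1$, the function $h$ and the equations
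are independent of $\tau$, and $R=\tau^{-1}$. This gives (ii).

We next prove connectedness. In the coordinates $t_i=\cos y_i$, the
intersection of $\Sigma=\{U=0\}$ with a cube
$\prod_i[l_i\pi,(l_i+1)\pi]$, $l_i\in\mathbb Z$, is the convex set
$\{t\in[-1,1]^k:\sum_it_i=0\}$. This set meets every facet of the cube,
so $\Sigma$ is connected. Now fix $p,q$ and consider the set
$$
 \{(y,\theta)\in\R^k\times\Sph^k:pU(y)=qz(\theta)\}.
$$
Starting at any of its points, move $y$ within a cube and $\theta$ along
a meridian so that all $\cos y_i$ and $z$ are multiplied by a common
factor decreasing from one to zero. This path stays in the set and ends
in its connected subset $\Sigma\times\{z=0\}$. Hence the set is
connected. Each slice of $W$ is a product of such a set with $J-1$
copies of $\Sigma$, up to dilations, so it is connected too.

For $y_*=(2\pi i/k)_{i=1}^k$, we have $U(y_*)=U(4y_*)=0$. If
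$z(\theta_*)=0$, the segment
$[1,2]\times\{(y_*,\ldots,y_*)\}\times\{\theta_*\}$ lies in $W$ and meets
every slice of the shell. This proves (i).

It remains to prove (iii). By \eqref{eq:self-similar}, it suffices to
consider $1\leq\tau\leq2$. For $v\in TW$, the Gauss equation and the
formula for the Hessian of a restricted function give
$$
 \Ric_f^W(v,v)=\Ric_f(v,v)+\sum_{j=1}^J
 \Bigl(\mathbf H_jA_j(v,v)-\bigl|A_j(v,\cdot)|_{TW}\bigr|^2
 -\Rm(v,e_j,e_j,v)\Bigr).
$$
By Lemma~\ref{lem:second-form}, \eqref{eq:ambient-sectional}, the bound
$P\leq Jk$, and Young's inequality, each term in the sum has absolute
value at most $C(P|\bar v|^2+\delta^2|v|^2)$. Therefore
\eqref{eq:ambient-ricci} yields
$$
 \Ric_f^W(v,v)\geq\bigl(ck^{-1/2}-C\delta^2\bigr)|v|^2
 +(\log k-C)P|\bar v|^2.
$$
Since $\delta^2=k^{-1}(\log k)^4$, this proves (iii) for large $k$.
\end{proof}

\section{Proof of the main theorem}
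\label{sec:proof}

Given $d\geq1$, take $J=d+2$ and fix $k$ and $W$ as in
Proposition~\ref{prop:submanifold}. From now on, constants may depend on
these choices. The generic $O(k)$-orbits in $W$ are $(k-1)$-spheres. The
remaining orbits are the fixed points, where $z=\pm1$. At such a point
$TW$ contains $T\Sph^k$, on which $O(k)$ acts in the standard way.
Hence $W/O(k)$ is a manifold with boundary of dimension
\begin{equation}\label{eq:m}
 m=(1+Jk+k-J)-(k-1)=Jk-d.
\end{equation}

We first replace the weight by a sphere factor, as in \cite{Lott}, and
close up the resulting manifold at $\tau=1$. For the latter we use
Perelman's gluing lemma \cite[Section~4]{PerelmanBetti}; a detailed proof
is given in \cite{BWW}. Suppose that two manifolds of positive Ricci
curvature have isometric compact boundaries, and that the sum of their
second fundamental forms with respect to the outward normals is positive
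definite. The lemma states that the glued metric can be smoothed in an
arbitrarily small neighborhood of the common boundary, keeping the Ricci
curvature positive. The smoothing interpolates the metrics of the
parallel hypersurfaces in the normal variable alone, so it preserves the
common symmetries of the two pieces.

\begin{lemma}\label{lem:unweighted}
There are an integer $N\geq2$ and an $O(k)\times O(N+1)$-invariant metric
$g_0$ on
$$
 M=\bigl((W\cap\{\tau\geq1\})\times\Sph^N\bigr)
 \cup_{Y\times\Sph^N}\bigl(Y\times\mathbb D^{N+1}\bigr)
$$
with the following properties, where $\tau$ is extended by one to
$Y\times\mathbb D^{N+1}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\Ric_{g_0}\geq c\tau^{-2}$ on $M$.
\item On $\{\tau\geq2\}$, we have $g_0=G|_W+w^2g_{\Sph^N}$, where $w$ is
a constant multiple of $e^{-f/N}$ and $w\leq C\tau$.
\item The group $\Gamma$ acts isometrically and cocompactly on
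$\{\tau\leq2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin by making the weight constant on $Y$. Choose $\tau_1\in(1,2)$
so that Proposition~\ref{prop:submanifold}(ii) applies on $[1,\tau_1]$.
There $\nabla^2\tau=-k^{-2}\tau^{-3}g_Y$. Let $\psi(\tau)$ be a smooth
function with $\psi'<0<\psi''$ on $[1,\tau_1)$ and $\psi=0$ on
$[\tau_1,\infty)$. Its Hessian $\psi''d\tau^2+\psi'\nabla^2\tau$ is
positive definite for $1\leq\tau<\tau_1$. Let $\eta(\tau)$ be a cutoff
function equal to one near $\tau=1$ and supported in $[1,\tau_1)$. For a
sufficiently large constant $b$, the function
$$
 f_1=(1-\eta)f+b\psi
$$
satisfies $\Ric^W_{f_1}\geq c\tau^{-2}$ on $W\cap\{\tau\geq1\}$ and
depends only on $\tau$ near $Y$.

By \eqref{eq:self-similar} and cocompactness, we have
$|\nabla f_1|^2+|\nabla^2f_1|\leq C\tau^{-2}$. Choose $N\geq\beta+Jk$
so large that
$$
 \Ric^W_{f_1}-N^{-1}df_1\otimes df_1\geq c\tau^{-2}.
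$$
For $\varepsilon_0>0$, set $w=\varepsilon_0e^{-f_1/N}$. Then
$w\leq C\varepsilon_0\tau$ by \eqref{eq:self-similar}. The left-hand side
above is the Ricci tensor of $G|_W+w^2g_{\Sph^N}$ in the directions of
$W$. The mixed components vanish, and the Ricci curvature in the
directions of $\Sph^N$ is
$$
 \frac{N-1}{w^2}-\frac{\Delta w}w-(N-1)\frac{|\nabla w|^2}{w^2}
 \geq\frac{N-1}{w^2}-\frac C{\tau^2}.
$$
This is at least $\tau^{-2}$ when $\varepsilon_0$ is small.

Put $a=\sqrt2\,w|_Y$. On $Y\times\mathbb D^{N+1}$, consider the metric
$$
 \varphi(\rho)^2g_Y+d\rho^2+a^2\sin^2(\rho/a)\,g_{\Sph^N},
 \qquad0\leq\rho\leq\frac{\pi a}4,
$$
where $\varphi=\exp\bigl(\kappa(\pi^2a^2/16-\rho^2)\bigr)$ and
$\kappa>0$ is fixed with $\Ric_Y\geq-\kappa$. As $\varepsilon_0\to0$,
its Ricci curvature is at least $\kappa-o(1)$ in the directions of $Y$
and equals $Na^{-2}+O(1)$ in the directions of the disk. It is therefore
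positive.

The two boundaries are isometric. In the directions of $Y$, their
outward principal curvatures are $1/k$ and $O(a)$. In the directions of
$\Sph^N$, they are $O(1)$ and $1/a$. The sum of the second fundamental
forms is thus positive definite for small $\varepsilon_0$. We apply the
gluing lemma to the quotients by $\Gamma$, inside $\{\tau<2\}$, and lift
the result. Property (i) on $\{\tau\leq2\}$ follows from cocompactness.
\end{proof}

We now shrink the orbits. The union of the principal orbits is a dense
open subset $B\times\Sph^{k-1}\times\Sph^N$ of $M$, with $\dim B=m$. By
invariance, the metric there has the form
$$
 g_0=g_B+y_1^2g_{\Sph^{k-1}}+y_2^2g_{\Sph^N}.
$$
The hypotheses of Lemma~\ref{lem:shrinking} are satisfied. On
$\{\tau\leq2\}$, this follows from cocompactness. On $\{\tau\geq2\}$,
self-similarity gives $y_1\leq C\tau$ and
$$
 |\Rm_W|+|\nabla f|^2+|\nabla^2f|\leq C\tau^{-2}.
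$$
Hence the curvature operator of $g_0$ is $O(\tau^{-2})$, apart from the
positive term $w^{-2}$ on $\Lambda^2T\Sph^N$.

Let $g$ be the metric given by Lemma~\ref{lem:shrinking}. Choosing first
$\gamma$ and then $\varepsilon$ sufficiently small, we obtain
\begin{equation}\label{eq:final-curvature}
 \Ric_g>0\,\,\text{and}\,\,
 \mathcal C_{m+1}(g)\geq c\,\varepsilon^{-4\gamma}\tau^{4\gamma-2}.
\end{equation}
The metrics $g$ and $g_0$ induce the same metric on the orbit space.
Moreover, $g\leq g_0$, and the orbits of $g$ have diameter at most
$C\tau^{1-2\gamma}$.

The coordinate $x:M\to\R^{Jk}$ is defined on all of $M$, and
$(\tau,x)$ is a proper map. Let $M_2=\{\tau=2\}\subset M$. The next lemma
describes the large-scale geometry of this hypersurface.

\begin{lemma}\label{lem:distance}
The manifold $(M,g)$ is connected and complete, and $\tau$ is Lipschitz.
Every point of $M$ lies within distance $C\tau$ of $M_2$. For
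$\omega\in M_2$ and $\omega'\in M$, we have
\begin{equation}\label{eq:distance-lower}
 |x(\omega)-x(\omega')|^{1/2}\leq C\bigl(1+d_g(\omega,\omega')\bigr).
\end{equation}
If also $\omega'\in M_2$, then
\begin{equation}\label{eq:distance-upper}
 d_g(\omega,\omega')\leq C\bigl(1+|x(\omega)-x(\omega')|^{1/2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The functions $\tau$ and $x$ are constant on the orbits. By
\eqref{eq:ambient-metric} on $\{\tau\geq2\}$ and by cocompactness on
$\{\tau\leq2\}$, we have
$$
 |d\tau|_g\leq C\,\,\text{and}\,\,|dx|_g\leq C\tau
$$
almost everywhere, with $C$ independent of $\varepsilon$. Along a path of
length $L$ starting on $M_2$, we therefore have $\tau\leq C(1+L)$, and
$x$ changes by at most $CL(1+L)$. This proves \eqref{eq:distance-lower}
and, by properness, completeness.

By Proposition~\ref{prop:submanifold}(i), for each $L$ there is $C_L$
such that any two points of $W\cap\{1\leq\tau\leq2\}$ whose
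$x$-coordinates differ by at most $L$ can be joined within this set by a
path of length at most $C_L$. In particular, each of its points can be
joined to both boundary slices by paths of bounded length. Apply
$\Phi^i$, and recall that $g\leq g_0$ and $w\leq C\tau$. For $i\geq1$, we
obtain two facts about the shell $\{2^i\leq\tau\leq2^{i+1}\}\subset M$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Each point can be joined to either boundary slice by a path of
length at most $C2^i$, along which $x$ changes by at most $C4^i$.
\item Two points whose $x$-coordinates differ by at most $L4^i$ lie at
distance at most $C_L2^i$.
\end{enumerate}
Descending through the shells by (a) shows that each point with
$\tau\geq2$ lies within distance $C\tau$ of $M_2$. For $\tau\leq2$, this
follows from cocompactness.

Given $\omega,\omega'\in M_2$, let $i\geq1$ be the least integer with
$4^i\geq|x(\omega)-x(\omega')|$. By (a), both points can be joined to
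$\{\tau=2^i\}$ by paths of length at most $C2^i$, and the
$x$-coordinates of the endpoints differ by at most $C4^i$. Now (b) gives
\eqref{eq:distance-upper}. It follows in particular that $M$ is
connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $o\in M_2$. Since $\tau\leq C(1+d_g(o,\cdot))$, the curvature
assertions follow from \eqref{eq:final-curvature} with $\alpha=4\gamma$,
provided that $\varepsilon$ is small enough.

Let $X$ be the pointed limit of $(M,\lambda_i^{-2}g,o)$ for a sequence
$\lambda_i\to\infty$. After passing to a subsequence and rescaling $X$,
we may assume that $\lambda_i=2^{s_i}$ with $s_i\in\mathbb N$. We may
also assume that the uniformly Lipschitz functions $\tau/\lambda_i$
converge to a function $\tau_\infty:X\to[0,\infty)$. Set
$$
 \mathcal S=\{\tau_\infty=0\}.
$$

Every point of $M$ lies within distance $C\tau$ of $M_2$, so $\mathcal S$
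is exactly the set of limits of points of $M_2$. By
\eqref{eq:distance-lower} and \eqref{eq:distance-upper}, a subsequence of
the maps $\lambda_i^{-2}x|_{M_2}$ converges to a map
$x_\infty:\mathcal S\to\R^{Jk}$ with
$$
 C^{-1}d_X(\omega,\omega')
 \leq|x_\infty(\omega)-x_\infty(\omega')|^{1/2}
 \leq Cd_X(\omega,\omega').
$$
The set $x(M_2)$ is $\Gamma$-invariant, so every point of $\R^{Jk}$ lies
within a fixed distance of it. Together with \eqref{eq:distance-upper},
this shows that $x_\infty$ is surjective. By \eqref{eq:m}, $\mathcal S$
is therefore bi-Lipschitz to $(\R^{m+d},|\cdot|^{1/2})$.

The set $X\setminus\mathcal S$ is nonempty, since $\{\tau=\lambda_i\}$
can be reached from $o$ by a path of length at most $C\lambda_i$. Let
$\omega_i\in M$ converge to a point $\omega\in X\setminus\mathcal S$.
Project $\omega_i$ to $W$ and apply $\Phi^{-s_i}$. By
\eqref{eq:distance-lower}, the resulting points stay in a compact subset
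of $W$, so we may assume that they converge. By \eqref{eq:self-similar},
$\Phi^{-s_i}$ identifies the orbit space of
$(\{\tau>2\},\lambda_i^{-2}g)$ locally isometrically with the subset
$\{\tau>2/\lambda_i\}$ of $W/O(k)$. Near $\omega_i$, the orbits have
diameter $O(\lambda_i^{-2\gamma})$ in the rescaled metric. Hence a
neighborhood of $\omega$ in $X$ is isometric to an open subset of
$W/O(k)$.

Thus $X\setminus\mathcal S$ is an $m$-dimensional manifold with boundary,
and its interior is a smooth Riemannian manifold. This interior is a
nonempty open subset of $X$, so it has positive measure for any limit
measure. All its tangent cones are $\R^m$, and hence $\dimr X=m$ by
\cite{ColdingNaber}.

Finally, $X$ is the union of $\mathcal S$, which is homeomorphic to
$\R^{m+d}$, and countably many compact sets of topological dimension at
most $m$. Monotonicity and the countable sum theorem for closed sets
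\cite[Chapter~III]{HurewiczWallman} give $\dimt X=m+d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Let $i\geq2$. The lattice $4^i\Gamma$ acts freely, isometrically, and
cocompactly on $(\{\tau\leq2^i\},g_0)$. By
Proposition~\ref{prop:submanifold}(ii) and \eqref{eq:self-similar}, near
the boundary the metric has the form
$$
 4^i\bigl(k^2dt^2+t^{-2}g_Y\bigr)
 +b_i^2\,t^{2(\beta+n_0)/N}e^{-2f|_Y/N}g_{\Sph^N},
 \qquad t=2^{-i}\tau\in[t_0,1],
$$
where $t_0\in(1/2,1)$ is independent of $i$ and $0<b_i\leq C2^i$. Fix a
smooth function $\sigma:[t_0,1]\to[t_0,1]$ equal to $t$ near $t_0$ and
constant near one. Replace $t$ by $\sigma(t)$ in the coefficients of
$g_Y$ and $g_{\Sph^N}$. The new metric is a product near the boundary.
Let $M_i$ be the double of its quotient by $4^i\Gamma$.

The hypotheses of Lemma~\ref{lem:shrinking} hold on $M_i$ with a constant
independent of $i$. Apply that lemma with small $\gamma$ and
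$\varepsilon$, also independent of $i$. The resulting metric has positive
Ricci curvature outside the modified collar and Ricci curvature at least
$-C4^{-i}$ inside it. It satisfies
$\mathcal C_{m+1}\geq2^{i(4\gamma-2)}$ everywhere. After multiplying the
metric by $4^{-i}$, we have
$$
 \Ric_{M_i}\geq-C\,\,\text{and}\,\,\mathcal C_{m+1}\geq2^{4\gamma i}.
$$

The proof of Lemma~\ref{lem:distance} applies to each half of $M_i$, with
$x$ taking values in the torus $\R^{Jk}/4^i\Gamma$. It bounds the
rescaled diameters, so a subsequence converges to a compact space $X$.
As in the proof of Theorem~\ref{thm:main}, the set $\{\tau_\infty=0\}$
consists of two snowflaked copies of $\R^{Jk}/\Gamma$. Its complement is
an $m$-dimensional manifold with boundary whose interior is Riemannian.
Hence \eqref{eq:dimensions} holds. A fixed rescaling gives
$\Ric_{M_i}\geq-1$.
\end{proof}

\appendix
\section{Doubly warped products}
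\label{sec:warped}

Let $l_1,l_2\geq2$, and let $O(l_1+1)\times O(l_2+1)$ act isometrically
on a Riemannian manifold $(M,g_0)$. Suppose that a dense open subset of
$M$ has the form $B^m\times\Sph^{l_1}\times\Sph^{l_2}$, with the standard
action and
$$
 g_0=g_B+y_1^2g_{\Sph^{l_1}}+y_2^2g_{\Sph^{l_2}}
$$
for positive functions $y_1,y_2$ on $B$. Write $V_i=T\Sph^{l_i}$. The
curvature operator preserves the subspaces $\Lambda^2TB$,
$TB\wedge V_i$, $V_1\wedge V_2$, and $\Lambda^2V_i$. On them it is given,
respectively, by
\begin{equation}\label{eq:blocks}
 \Rm_B,\qquad-\frac{\nabla^2y_i}{y_i},\qquad
 -\frac{\langle\nabla y_1,\nabla y_2\rangle}{y_1y_2},\qquad
 \frac{1-|\nabla y_i|^2}{y_i^2}.
\end{equation}

\begin{lemma}\label{lem:shrinking}
Suppose that there are a function $\tau:M\to[1,\infty)$, continuous and
invariant, and a constant $C_0$ such that $y_i\leq C_0\tau$, the first
three quantities in \eqref{eq:blocks} have norm at most $C_0\tau^{-2}$,
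and the last is at least $-C_0\tau^{-2}$. For $0<\gamma\leq1/4$ and
$0<\varepsilon\leq1$, set
$$
 \chi(y)=y\bigl(1+y^2/\varepsilon^2\bigr)^{-\gamma}
 \,\,\text{and}\,\,
 g=g_B+\chi(y_1)^2g_{\Sph^{l_1}}+\chi(y_2)^2g_{\Sph^{l_2}}.
$$
Then $g$ extends to a smooth metric on $M$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\Ric_g\geq-C\tau^{-2}$ everywhere. On any open set where
$\Ric_{g_0}\geq\kappa\tau^{-2}$ with $\kappa>0$, we have
$\Ric_g\geq(\kappa/4-C\gamma)\tau^{-2}$.
\item We have
$\mathcal C_{m+1}(g)\geq
c\,\varepsilon^{-4\gamma}\tau^{4\gamma-2}-C\tau^{-2}$.
\end{enumerate}
Here $C$ depends only on $C_0$ and $\dim M$, and $c>0$ depends only on
$C_0$ and $\gamma$.
\end{lemma}

\begin{proof}
Consider the standard rotation fields of the $i$-th factor. The sum of
their squared $g_0$-norms is $l_iy_i^2$, and the sum of the squares of
their dual one-forms is $y_i^4g_{\Sph^{l_i}}$. Both are therefore smooth
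on $M$. Since $(\chi(y)^2-y^2)/y^4$ is a smooth function of $y^2$, the
tensor $g-g_0$ is smooth on $M$. Since $\chi(y_i)/y_i$ is locally bounded
away from zero, $g$ is positive definite. By continuity, it suffices to
prove (i) and (ii) on the dense open set.

Direct differentiation gives
$$
 0<\chi'\leq1,\quad\chi''\leq0,\,\,\text{and}\,\,
 1-2\gamma\leq\frac{y\chi'}\chi\leq1.
$$
Write $\chi_i=\chi(y_i)$ and
$$
 \vartheta_i=\frac{y_i\chi'(y_i)}{\chi_i},\qquad
 \mu_i=\frac{1-\chi'(y_i)^2}{\chi_i^2}\geq0.
$$
For the metric $g$, the first quantity in \eqref{eq:blocks} is unchanged,
and the other three become
\begin{equation}\label{eq:new-blocks}
\begin{gathered}
 -\vartheta_i\frac{\nabla^2y_i}{y_i}
 -\frac{\chi''(y_i)}{\chi_i}\,dy_i\otimes dy_i,\qquad
 -\vartheta_1\vartheta_2
 \frac{\langle\nabla y_1,\nabla y_2\rangle}{y_1y_2},\\
 \vartheta_i^2\,\frac{1-|\nabla y_i|^2}{y_i^2}+\mu_i.
\end{gathered}
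\end{equation}
If $\Pi_i$ denotes the orthogonal projection onto $\Lambda^2V_i$, the
curvature operator of $g$ therefore satisfies
\begin{equation}\label{eq:operator}
 \Rm_g\geq-C\tau^{-2}+\mu_1\Pi_1+\mu_2\Pi_2.
\end{equation}
In particular, $\Ric_g\geq-C\tau^{-2}$.

Both Ricci tensors are block diagonal with respect to
$TB\oplus V_1\oplus V_2$. By \eqref{eq:new-blocks}, we have
$\Ric_g\geq\Ric_{g_0}-C\gamma\tau^{-2}$ on $TB$. On $V_i$, the eigenvalue
of $\Ric_g$ is at least $\vartheta_i^2$ times that of $\Ric_{g_0}$, minus
$C\gamma\tau^{-2}$. Since $\vartheta_i^2\geq1/4$, this proves (i).

For $\varepsilon=1$, the function
$(1+y^2)^{1-2\gamma}(1-\chi'^2)/\chi^2$ is positive on $(0,\infty)$ and
tends to $6\gamma$ at zero and to one at infinity. It is thus bounded
below by some $c_\gamma>0$. By scaling, for general $\varepsilon$ we get
$$
 \mu_i\geq c_\gamma\,\varepsilon^{-4\gamma}
 (\varepsilon^2+y_i^2)^{2\gamma-1}
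 \geq c\,\varepsilon^{-4\gamma}\tau^{4\gamma-2}.
$$
The subspace $V_1\oplus V_2$ has codimension $m$, so every
$(m+1)$-plane contains a unit vector $e_1=v_1+v_2$ with $v_i\in V_i$.
Take it as the first vector of the basis in the definition of
$\mathcal C_{m+1}$. Then
$$
 \sum_{b>1}|\Pi_i(e_1\wedge e_b)|^2=(l_i-1)|v_i|^2\geq|v_i|^2.
$$
Hence \eqref{eq:operator} gives
$\mathcal C_{m+1}(g)\geq\min\{\mu_1,\mu_2\}-C\tau^{-2}$, which proves
(ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Antonelli}
G.~Antonelli, \emph{Universal volume growth bounds from positive
intermediate curvature}, arXiv:2608.14507.

\bibitem{AntonelliXu}
G.~Antonelli and K.~Xu, \emph{New spectral Bishop--Gromov and
Bonnet--Myers theorems and applications to isoperimetry},
arXiv:2405.08918.

\bibitem{BWW}
B.~Botvinnik, M.~Walsh, and D.~Wraith, \emph{Homotopy groups of the
observer moduli space of Ricci positive metrics}, Geom. Topol.
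\textbf{23} (2019), 3003--3040.

\bibitem{BHJ}
S.~Brendle, S.~Hirsch, and F.~Johne, \emph{A generalization of Geroch's
conjecture}, Comm. Pure Appl. Math. \textbf{77} (2024), 441--456.

\bibitem{BrueDeng}
E.~Bru\`e and Q.~Deng, \emph{Topology of two-dimensional collapsed spaces
with lower Ricci bounds}, arXiv:2606.19189.

\bibitem{BrueSemola}
E.~Bru\`e and D.~Semola, \emph{Constancy of the dimension for
$\mathrm{RCD}(K,N)$ spaces via regularity of Lagrangian flows},
Comm. Pure Appl. Math. \textbf{73} (2020), 1141--1204.

\bibitem{CMT}
G.~Carron, I.~Mondello, and D.~Tewodrose, \emph{Kato meets
Bakry--\'Emery}, arXiv preprint, 2023.

\bibitem{CheegerColding}
J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci
curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997),
406--480.

\bibitem{Chen}
L.~Chen, \emph{A remark on regular points of Ricci limit spaces},
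Front. Math. China \textbf{11} (2016), 21--26.

\bibitem{ColdingNaber}
T.~H. Colding and A.~Naber, \emph{Sharp H\"older continuity of tangent
cones for spaces with a lower Ricci curvature bound and applications},
Ann. of Math. (2) \textbf{176} (2012), 1173--1229.

\bibitem{DHPW}
X.~Dai, S.~Honda, J.~Pan, and G.~Wei, \emph{Singular Weyl's law with
Ricci curvature bounded below}, Trans. Amer. Math. Soc. Ser. B
\textbf{10} (2023), 1212--1253.

\bibitem{Ge}
J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture},
arXiv:2608.13553.

\bibitem{Gromov}
M.~Gromov, \emph{Large Riemannian manifolds}, Curvature and topology of
Riemannian manifolds (Katata, 1985), Lecture Notes in Math., vol. 1201,
Springer, 1986, 108--121.

\bibitem{HNW}
E.~Hupp, A.~Naber, and K.-H. Wang, \emph{Lower Ricci curvature and
nonexistence of manifold structure}, Geom. Topol. \textbf{29} (2025),
443--477.

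\bibitem{HurewiczWallman}
W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University
Press, 1941.

\bibitem{Ilmanen}
T.~Ilmanen, \emph{Elliptic regularization and partial regularity for
motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108} (1994),
no.~520.

\bibitem{KitabeppuLakzian}
Y.~Kitabeppu and S.~Lakzian, \emph{Characterization of low dimensional
$\mathrm{RCD}^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces \textbf{4}
(2016), 187--215.

\bibitem{Koirala}
R.~Koirala, \emph{Volume growth under positive intermediate curvature and
a Ricci lower bound}, arXiv:2608.17977.

\bibitem{KongZhu}
B.~Kong and X.~Zhu, \emph{Positive scalar curvature and volume growth},
arXiv:2608.14438.

\bibitem{Lott}
J.~Lott, \emph{Some geometric properties of the Bakry--\'Emery--Ricci
tensor}, Comment. Math. Helv. \textbf{78} (2003), 865--883.

\bibitem{MBO}
B.~Merriman, J.~K. Bence, and S.~J. Osher, \emph{Motion of multiple
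junctions: a level set approach}, J. Comput. Phys. \textbf{112} (1994),
334--363.

\bibitem{PanWei}
J.~Pan and G.~Wei, \emph{Examples of Ricci limit spaces with non-integer
Hausdorff dimension}, Geom. Funct. Anal. \textbf{32} (2022), 676--685.

\bibitem{PerelmanBetti}
G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature
with big volume and large Betti numbers}, Comparison geometry, MSRI
Publ., vol.~30, Cambridge University Press, 1997, 157--163.

\bibitem{PerelmanEntropy}
G.~Perelman, \emph{The entropy formula for the Ricci flow and its
geometric applications}, arXiv:math/0211159.

\bibitem{ZhouZhu}
J.~Zhou and J.~Zhu, \emph{Optimal volume bound and volume growth for
Ricci-nonnegative manifolds with positive bi-Ricci curvature},
arXiv preprint, 2024.

\bibitem{Zhou}
S.~Zhou, \emph{Examples of Ricci limit spaces with infinite bubbles},
arXiv:2611.33884.

\bibitem{Zhu}
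J.~Zhu, \emph{Sharp volume estimates under positive bi-Ricci curvature in
all dimensions}, arXiv preprint, November 2026.

\end{thebibliography}

\end{document}
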